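# The Grunwald problem and Noether's problem for the spin covers of the alternating and symmetric groups

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

For $n\ge4$, let $\tilde S_n^+$ and $\tilde S_n^-$ be the central extensions of $S_n$ by $\pm1$ in which double transpositions lift to elements of order 4, and transpositions lift to elements of order 2 and 4 respectively. Let $\tilde A_n$ be their common restriction to $A_n$. Thus $\tilde A_4=\mathrm{SL}_2(\mathbf F_3)$ and $\tilde A_6=\mathrm{SL}_2(\mathbf F_9)$. Write $\Gamma_K$ for the absolute Galois group of a field $K$.

Our main result solves the Grunwald problem for all these groups, with no exceptional places.

**Theorem A.** *Let $G$ be $\tilde A_n$, $\tilde S_n^+$ or $\tilde S_n^-$, with $n\ge4$. Let $k$ be a number field, $S$ a finite set of places, and $\varphi_v:\Gamma_{k_v}\to G$ $(v\in S)$ continuous homomorphisms. There is a continuous surjection $\Gamma_k\to G$ whose restriction to $\Gamma_{k_v}$ is conjugate to $\varphi_v$ for every $v\in S$.*

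Noether's problem asks whether $k(G)=k(x_g:g\in G)^G$ is rational over $k$. If it is, and $k$ is infinite, then $G$ has a generic polynomial over $k$.

**Theorem B.** *Let $k$ be a field of characteristic 0.*

1. *The field $k(G)$ is rational for $G=\tilde S_6^\pm,\ \tilde S_7^\pm,\ \tilde S_8^-,\ \tilde S_9^-,\ \tilde A_{10},\ \tilde A_{11}$. If $\sqrt{-1}\in k$, the same holds for $\tilde S_8^+$ and $\tilde S_9^+$.*
2. *For $G=\tilde A_6,\ \tilde A_7,\ \tilde S_4^-,\ \tilde S_5^-$, the following are equivalent:*
   - *$k(G)$ is rational;*
   - *$G$ has a generic polynomial over $k$;*
   - *$\sqrt2\in k$, or $-1$ is a sum of two squares in $k(\sqrt2)$.*

For a number field, the last condition says that $k$ contains $\sqrt2$ or is totally imaginary. We do not settle Noether's problem for $\tilde A_8$, $\tilde A_9$, or the larger groups not listed.

### Previous results

*The Grunwald problem.* The answer is positive for groups with a generic polynomial [Sa]. By the recent theorem of Scavia, Tschinkel and Zhang [STZ], these include all $A_n$. Up to the Brauer–Manin obstruction, the problem is solved for supersolvable groups [HW], for solvable groups [De], and for certain extensions with non-solvable kernel [BN]. These results do not cover non-split central extensions of $A_n$ for $n\geq 6$.

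Mestre [M90] realized $\tilde A_n$ regularly over $\mathbf Q$, and Plans [P03] studied tamely ramified realizations. Specializing a regular extension allows one to impose unramified conditions, and some ramified ones, at large primes [DG, KLN]. To my knowledge Theorem A is new for every $n\ge6$.

*Noether's problem.* Serre showed that the groups in Theorem B(2) have no generic polynomial over $\mathbf Q$ [GMS, §33]. So Theorem A cannot be proved through generic polynomials alone. Plans [P09] reduced odd $n$ to $n-1$ and obtained positive results for $n\le5$.

Kang and Zhou [KZ] proved rationality for $\tilde S_4^-$ and $\tilde S_5^-$ when $k(\zeta_8)/k$ is cyclic. They asked what happens over other fields, and what happens for $\mathrm{SL}_2(\mathbf F_9)$. Theorem B(2) answers both questions in characteristic 0.

### Method

We follow the idea of Mestre's proof that $\mathrm{SL}_2(\mathbf F_3)$ has a generic polynomial [M06]. He changes coordinates birationally on the space of quartics, using an auxiliary polynomial of lower degree that carries the discriminant. In the new coordinates the Witt invariant of the trace form is simple enough that one can solve for its vanishing.

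We do this in every degree $n$, with an auxiliary polynomial of degree $\lfloor n/2\rfloor$ that carries the whole trace form. Our coordinates come from Calogero–Moser matrices [KKS, Wi]. Such matrices were first applied to Noether's problem in [STZ], to simplify the discriminant. The new point is that they also control trace forms.

### Conventions

All fields have characteristic 0. We write $(a,b)$ for a quaternion algebra or its Brauer class, and put $\mathbb H=(-1,-1)$. For $q=\langle a_1,\dots,a_n\rangle$, put $d(q)=\prod a_i$ and $w(q)=\sum_{i<j}(a_i,a_j)$. We use the rules $(a,a)=(a,-1)$, $(2,-1)=0$, and
$$w(q\perp q')=w(q)+w(q')+(d(q),d(q')),\qquad w(\langle c\rangle q)=w(q)+(c,d(q))\ \text{ if }4\mid n.$$

Let $E$ be the étale algebra of a homomorphism $\rho:\Gamma_K\to S_n$, and let $q_E(x)=\operatorname{Tr}(x^2)$. By Serre's formula [Se], the obstruction to lifting $\rho$ to $\tilde S_n^\pm$ is
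$$w(q_E)+(\pm2,d(q_E))\in \operatorname{Br}K. \tag{1}$$

## 2. Halving a trace form

Let $P_n$ be the affine space of monic polynomials of degree $n$. Call $g\in P_m(K)$ *admissible* if it is separable and $g(0)\ne0$. For such $g$, let $F=K[x]/(g)$ and let $a\in F$ be the class of $x$. Put
$$N(g)=N_{F/K}(a)=(-1)^mg(0),\qquad Q_g=\langle2\rangle\big(\operatorname{Tr}_F\langle1\rangle\perp\operatorname{Tr}_F\langle a\rangle\big).$$
Then $Q_g$ is the trace form of $K[y]/(g(y^2))$, and $d(Q_g)=N(g)$.

**Proposition 1.** *Let $n=2m+\varepsilon$ with $\varepsilon\in\{0,1\}$. There is a $\mathbf Q$-isomorphism $f\mapsto(g,h)$ from a dense open set $U\subset P_n$ onto a dense open subset of $P_m\times\mathbf A^{n-m}$ with the following property. For every field $K$ and every $f\in U(K)$, the polynomial $f$ is separable, $g$ is admissible, and*
$$q_{K[x]/(f)}\cong Q_g\perp\varepsilon\langle1\rangle .$$

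*Proof.* Consider systems $(V,b,X,Y,v)$ in which $b$ is a nondegenerate symmetric form on an $n$-dimensional space $V$, the operator $X$ is self-adjoint, $Y$ is skew-adjoint, $v\in V$, and
$$XY-YX+1=v\,b(v,\cdot). \tag{2}$$
We classify them in two ways. In both we use that a commutator with a diagonal matrix has zero diagonal.

(a) Suppose $X$ has separable characteristic polynomial $f=\prod(x-x_i)$. Over $\bar K$, decompose $v=\sum v_i$ along the eigenlines of $X$. The diagonal of (2) gives $b(v_i,v_i)=1$, so the $v_i$ form an orthonormal basis. In this basis
$$Y_{ii}=0,\qquad Y_{ij}=1/(x_i-x_j)\quad(i\ne j).$$
Conversely, these formulas define a system on $K[x]/(f)$ for every separable $f$.

(b) Suppose $Y$ has separable characteristic polynomial $\chi$. Then $\chi(t)=(-1)^mt^\varepsilon g(-t^2)$ with $g$ admissible. Decompose $v=\sum v_\lambda$ along the eigenlines of $Y$. We have $b(v_\lambda,v_\mu)=0$ unless $\mu=-\lambda$, and the diagonal of (2) gives $b(v_\lambda,v_{-\lambda})=1$. In the basis $(v_\lambda)$, equation (2) reads
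$$X_{\mu\lambda}=1/(\lambda-\mu)\quad(\mu\ne\lambda).$$
Self-adjointness of $X$ then says only that $X_{\lambda\lambda}=X_{-\lambda,-\lambda}$. Thus $X_{\lambda\lambda}=h(\lambda^2)$ for a unique polynomial $h$ of degree less than $n-m$. Conversely, every such pair $(g,h)$ defines a system on $K[t]/(\chi)$.

Some systems satisfy both hypotheses. In (a), take $x_{2j-1}=Rj$ and $x_{2j}=Rj+1/j$. As $R\to\infty$, the eigenvalues of $Y$ tend to the distinct numbers $\pm j\sqrt{-1}$ $(1\le j\le m)$, together with $0$ if $n$ is odd.

The two classifications therefore give mutually inverse maps between nonempty open sets. These maps are morphisms over $\mathbf Q$, because $f$ and $\chi$ are characteristic polynomials and $h$ is determined linearly by the traces of the $XY^{2j}$.

By (a), $b$ is the trace form of $K[x]/(f)$. By (b), the map $p\mapsto p(Y)v$ identifies $b$ with the form $\operatorname{Tr}(p(t)p(-t))$ on $K[t]/(\chi)$. This algebra is $(F\oplus Ft)\times K^\varepsilon$ with $t^2=-a$, so the form is $Q_g\perp\varepsilon\langle1\rangle$. ∎

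Comparing determinants at the generic point gives a unit $\theta$ on $U$ with
$$\operatorname{disc}f=\theta(f)^2N(g). \tag{3}$$

## 3. The Grunwald problem

In this section $k$ is a number field.

**Proposition 2.** *Let $m\ge2$, $d\in k^\times$ and $\omega\in\operatorname{Br}(k)[2]$. Let $S$ be a finite set of places containing the archimedean and dyadic places, those where $d$ has odd valuation, and those where $\omega_v\neq0$. For $v\in S$, let $g_v\in P_m(k_v)$ be admissible and let $z_v\in k_v^\times$, with*
$$N(g_v)=dz_v^2,\qquad w(Q_{g_v})=\omega_v.$$
*Then there is a pair $(g,z)$ over $k$, arbitrarily close to all the $(g_v,z_v)$, with $N(g)=dz^2$ and $w(Q_g)=\omega$.*

*Proof.* Write $w(F,a)$ for the Witt invariant of $\langle2\rangle(\operatorname{Tr}_F\langle1\rangle\perp\operatorname{Tr}_F\langle a\rangle)$. It depends on $a$ only modulo squares. We use the following local fact.

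$(*)$ *Let $v$ be finite and non-dyadic. If $F_v=F'\times F''$ with $F''$ unramified, and $a=(-1,\text{unit})$ modulo squares, then $w(F_v,a)=0$.*

Indeed, $F'$ contributes a hyperbolic form and $F''$ a unimodular form.

Enlarge $S$ by one place for each cycle type in $S_m$. At this place take the unramified algebra of that type. Let $g_v$ be the characteristic polynomial of a generator which is a unit with norm in $dk_v^{\times2}$; this is possible because all units are norms. The hypotheses persist by $(*)$. Now every $g$ over $k$ close to all the $g_v$ has Galois group $S_m$, since no proper subgroup of a finite group meets every conjugacy class.

**Step 1: choosing the field.** Choose $z_0\in k^\times$ close to the $z_v$, and put $e=dz_0^2$. In the projective space of binary forms $c_0x^m+c_1x^{m-1}y+\dots+c_my^m$, let $H$ be the hyperplane $c_m=(-1)^me\,c_0$. Let $Z\subset H$ be the closed set of forms that have at most $m-2$ distinct zeros on $\mathbf P^1$, or that satisfy $c_0=c_1=0$.

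The set $Z$ has codimension at least 2 in $H$. This is clear for the locus $c_0=c_1=0$. The forms with at most $m-2$ distinct zeros make up a set of dimension at most $m-2$ in $\mathbf P^m$. Its components are $\mathrm{SL}_2$-stable, so none lies in a hyperplane.

Choose a monic $g_0\in H(k)\setminus Z$ close to the $g_v$. By the codimension bound, there is $r\in H(k)$ with $c_0=0$ such that the line through $g_0$ and $r$ misses $Z$. In particular $r$ has a simple zero at $\infty$. Outside a finite set $S_1\supset S$, the forms $g_0$ and $r$ are integral, $e$ and the coefficient $c_1$ of $r$ are units, and the reduction of the line misses the corresponding set $Z$.

Choose $t\in k$ very small at $S$ and very large at $S_1\setminus S$. Let $F=k(a_0)$, where $a_0$ is a root of $g_0+tr$. Then $N_{F/k}(a_0)=e$. At every $v\notin S$ one of the following holds:

- (i) $F_v$ has a factor $k_v$;
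- (ii) $a_0$ is a unit, and $F_v=F'\times F''$ with $F''$ unramified and $F'$ either zero or a ramified quadratic field.

To see this, suppose first that $v\in S_1\setminus S$, or that $v\notin S_1$ and $v(t)<0$. Then the simple zero $\infty$ of $r$ deforms to a $k_v$-rational zero of $t^{-1}g_0+r$, which gives (i). Otherwise $g_0+tr$ is integral with unit constant term, and its reduction has at least $m-1$ distinct roots. Hensel's lemma gives (ii).

**Step 2: local corrections.** Number the roots $1,\dots,m$. Let $L$ be the étale algebra of unordered pairs of roots. It is a field, because the Galois group is $S_m$. On geometric components, define
$$\nu:L^\times\to F^\times,\qquad \nu(\pi)_i=\prod_{j\ne i}\pi_{\{i,j\}}.$$
Then $N_{F/k}(\nu(\pi))=N_{L/k}(\pi)^2$. We claim that for every $v\notin S$ there is $\pi_v\in L_v^\times$ with $w(F_v,a_0\nu(\pi_v))=0$.

In case (i), let root 1 be rational. Take $\pi_{\{1,j\}}=-1/a_{0,j}$ and all other components equal to 1. Then $a_0\nu(\pi_v)$ equals $-1$ away from the factor $k_v$. Taking norms shows that its component on $k_v$ is $\pm d$ modulo squares. Since $v(d)$ is even, $(*)$ applies.

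In case (ii), take $\pi_v=1$ if $F'=0$. Otherwise let $F'$ correspond to the roots 1 and 2. On $F'$, the unit $a_0$ equals some unit $c$ of $k_v$ modulo squares. Take $\pi_{\{1,2\}}=-c$ and all other components equal to 1. Again $(*)$ applies.

**Step 3: reciprocity.** Let $\Sigma\supset S$ be a finite set outside which $F$ is unramified and $a_0$ is a unit. Put $\pi_v=1$ for $v\in S$.

Every ray class of $L$ contains infinitely many primes. Together with weak approximation, this gives $\pi\in L^\times$ such that $\pi\in\pi_vL_v^{\times2}$ for $v\in\Sigma$, and $\pi$ is a unit outside $\Sigma$ except at a single prime of $L$.

Put $a=a_0\nu(\pi)$. The classes $w(F,a)$ and $\omega$ agree on $S$ by continuity, and on $\Sigma\setminus S$ by Step 2. By $(*)$ they agree at all remaining places, with at most one exception. The reciprocity law and the Hasse principle for $\operatorname{Br}k$ give $w(F,a)=\omega$.

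Finally, multiply $\pi$ by a square so that it is close to 1 at $S$. Let $g$ be the characteristic polynomial of $a$, and put $z=z_0N_{L/k}(\pi)$. ∎

### Proof of Theorem A

Put $\bar G=G/\{\pm1\}$. Add the missing archimedean and dyadic places to $S$, with trivial $\varphi_v$. For each conjugacy class of $G$, add a finite place with an unramified $\varphi_v$ sending Frobenius into that class. Every solution is then surjective. Let $E_v$ be the étale algebra of degree $n$ defined by $\varphi_v$.

If $\bar G=A_n$, put $d=1$ and $\omega=0$.

If $G=\tilde S_n^\pm$, choose $d\in k^\times$ representing the discriminant of $E_v$ for each $v\in S$, and put $\omega=(\pm2,d)$. Suppose $v\notin S$ and $v(d)$ is odd, and let $u$ be a nonsquare unit of $k_v$. The algebras
$$k_v(\sqrt d)\times k_v^{n-2},\qquad k_v(\sqrt{du})\times k_v(\sqrt u)\times k_v^{n-4}$$
both have discriminant $d$, and their Witt invariants differ by $(du,u)\ne0$. So one of them has invariant $\omega_v$, and by (1) it comes from a homomorphism $\varphi_v$ to $G$. Add all such $v$ to $S$, with these $\varphi_v$.

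In both cases $S$ is now as in Proposition 2. By (1), $w(q_{E_v})=\omega_v$ for all $v\in S$.

A general element of $E_v$ is a generator whose characteristic polynomial $f_v$ lies in $U(k_v)$. Let $(g_v,h_v)$ correspond to $f_v$, and choose $z_v$ with $N(g_v)=dz_v^2$. When $\bar G=A_n$, a separable polynomial together with a square root of its discriminant defines an $A_n$-torsor. In that case use (3) to choose the sign of $z_v$ so that $(f_v,\theta(f_v)z_v)$ defines the torsor given by $\varphi_v$.

Take $(g,z)$ from Proposition 2, and take $h$ close to the $h_v$. Let $f\in U(k)$ correspond to $(g,h)$. By Proposition 1, its trace form has discriminant $d$ and Witt invariant $\omega$.

The polynomial $f$, together with $\theta(f)z$ in the alternating case, defines a homomorphism $\rho:\Gamma_k\to\bar G$. The fibres of a finite étale torsor over $k_v$-points are locally constant up to isomorphism. Hence $\rho|_{\Gamma_{k_v}}$ is conjugate to the image of $\varphi_v$ in $\bar G$ for every $v\in S$.

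By (1), $\rho$ lifts to $\tilde\rho:\Gamma_k\to G$. After conjugating $\varphi_v$, we have $\tilde\rho|_{\Gamma_{k_v}}=\varphi_v\chi_v$ for characters $\chi_v$ with values in $\pm1$. Weak approximation in $k^\times$ gives a global character $\chi$ with values in $\pm1$ and these restrictions. Then $\tilde\rho\chi$ is the required homomorphism. ∎

## 4. A second change of variables

From now on $k$ is any field of characteristic 0.

For nonzero $\tau_1,\dots,\tau_{s-1}$, put
$$T(\tau)=\langle1,\ \tau_1,\ \tau_1\tau_2,\ \dots,\ \tau_1\cdots\tau_{s-1}\rangle.$$
Let $\mathcal T(c,\tau)$ be the quadratic space $\langle c\rangle T(\tau)$, with orthogonal basis $u_1,\dots,u_s$. Equip it with the linear form given by pairing with $u_1$, and with the skew-adjoint operator
$$u_i\mapsto u_{i+1}-\tau_{i-1}u_{i-1}\qquad(u_0=u_{s+1}=0).$$
For $s=2,3,4$, the characteristic polynomial of this operator is respectively
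$$t^2+\tau_1,\qquad t^3+(\tau_1+\tau_2)t,\qquad t^4+(\tau_1+\tau_2+\tau_3)t^2+\tau_1\tau_3.$$

**Proposition 3.** *Let $m=s+\eta$ with $s\in\{2,4\}$ and $\eta\in\{0,1\}$, and let $g$ be the generic point of $P_m$. The field $k(P_m)$ has independent generators $c,\beta_1,\dots,\beta_{s-1}$, together with $c_0$ if $\eta=1$, such that*
$$Q_g\cong\langle2\rangle\big(\langle s\rangle T(\gamma)\perp\langle c\rangle T(\beta)\big)\perp\eta\langle2,2c_0\rangle .$$
*Here $\gamma_1=1+\beta_1$ if $s=2$. If $s=4$, put $p=\beta_1+\beta_2+\beta_3$ and $r=\beta_1\beta_3$; the $\gamma_i$ are then defined by*
$$\gamma_2+\gamma_3=1+p/2,\qquad\gamma_1=4+\gamma_2+\gamma_3,\qquad\gamma_1\gamma_3=1+p+r. \tag{4}$$

The operator $Y$ below is twice the matrix used in [STZ], and the birationality is a variant of their Proposition 3.

*Proof.* Consider data $(V,b,Y,\ell)$ in which $\dim V=m$, the form $b$ is nondegenerate and symmetric, $Y$ is skew-adjoint, and $\ell\in V^*$. Suppose no sum of two eigenvalues of $Y$, equal or not, is 2. Then there is a unique bilinear form $\phi$, necessarily symmetric, with
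$$\phi((1-Y)x,y)+\phi(x,(1-Y)y)=2\ell(x)\ell(y). \tag{5}$$

Suppose also that $\phi$ is nondegenerate, and that the operator $A$ defined by $b=\phi(A\,\cdot,\cdot)$ has separable characteristic polynomial $g=\prod(x-a_i)$. An eigenbasis $(e_i)$ of $A$ is orthogonal for both forms. In it $Y_{ii}=0$, so (5) gives $\phi(e_i,e_i)=\ell(e_i)^2$. Normalize so that $\ell(e_i)=1$. For $i\neq j$ we get $Y_{ij}+Y_{ji}=-2$ and $a_iY_{ij}+a_jY_{ji}=0$, so
$$Y_{ij}=2a_j/(a_i-a_j).$$
Thus such data are classified by $g$, and
$$\phi\cong\operatorname{Tr}_F\langle1\rangle,\qquad b\cong\operatorname{Tr}_F\langle a\rangle.$$
These open conditions can be met: for distinct positive real $a_i$, the form $b$ is definite, so the eigenvalues of $Y$ are purely imaginary.

On the other hand, general data split as $V=V_0\perp\ker Y$, where $V_0=\operatorname{im}Y$ has dimension $s$. Write $\ell=b(u_1+u',\cdot)$ with $u_1\in V_0$ and $u'\in\ker Y$. Orthogonalizing $u_1,Yu_1,Y^2u_1,\dots$ identifies $V_0$ with a unique $\mathcal T(c,\beta)$. If $\eta=1$, put $c_0=b(u',u')$.

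Over $\bar k$ we may fix $b$, and the pairs $(Y,\ell)$ then form an irreducible variety. So both normal forms apply on a dense open set. They are defined over $k$, and give the asserted birational coordinates.

It remains to compute $\phi$. Let $\phi',Y',\ell'$ be the form, operator and linear form of $\mathcal T(s,\gamma)$, and on that space put $Y''=Y'+1-u_1\ell'$. Then $(\phi',Y'',\ell')$ satisfies (5). For $s=2$ we have $\det(t+1-Y'')=t^2+2t+\gamma_1$. For $s=4$ we have
$$\det(t+1-Y'')=t^4+(\gamma_1+\gamma_2+\gamma_3)t^2+\gamma_1\gamma_3+4\big(t^3+(\gamma_2+\gamma_3)t\big).$$
By the definition of the $\gamma_i$, the operators $Y''$ and $Y|_{V_0}$ have the same characteristic polynomial. The forms $\ell'$ and $\ell|_{V_0}$ are cyclic vectors for their transposes. Hence the pairs $(Y'',\ell')$ and $(Y,\ell)|_{V_0}$ are isomorphic, and uniqueness in (5) gives $\phi|_{V_0}\cong\langle s\rangle T(\gamma)$.

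If $\eta=1$, let $x$ span the $\phi$-orthogonal complement of $V_0$. Since $Yx\in V_0$, equation (5) gives $\phi(x,x)=\ell(x)^2$. So this complement is $\langle1\rangle$. ∎

## 5. Rationality

### 5.1. Reduction to a Brauer class

For $\alpha\in\operatorname{Br}K$, let $K(\alpha)$ be the function field of the Severi–Brauer variety of the division algebra in the class $\alpha$. Every Severi–Brauer variety of this class has a function field purely transcendental over $K(\alpha)$.

Let $K_G=k(x_1,\dots,x_n)^{\bar G}$, and let $\alpha_G$ be the class (1) of the generic $\bar G$-torsor.

**Lemma 4.** *The field $k(G)$ is purely transcendental over $K_G(\alpha_G)$.*

*Proof.* Let $V$ be the permutation representation, and let $R$ be the part of the regular representation on which $-1\in G$ acts by $-1$. Then $V\oplus R$ is a faithful summand of the regular representation. By the no-name lemma, $k(G)$ is purely transcendental over $k(V\oplus R)^G$. By Hilbert 90, the latter is purely transcendental over $k(V\times\mathbf P(R))^{\bar G}$. This is the function field of a Severi–Brauer variety of class $\alpha_G$ over $K_G$. ∎

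Write $L\sim L'$ if $L$ and $L'$ have $k$-isomorphic purely transcendental extensions of transcendence degree 40 over $k$. The classes below have index at most 8, and all the auxiliary fields have transcendence degree less than 40. Since $|G|\ge48$ in Theorem B, the relation $K_G(\alpha_G)\sim k$ implies that $k(G)$ is rational.

Call a geometrically integral $K$-variety $W$ a *splitting variety* for $\kappa\in\operatorname{Br}K$ if, for every field $L\supset K$, it has an $L$-point exactly when $\kappa_L=0$, and is then $L$-rational. We use two examples:

- the conic $x^2-ay^2=b$, for $\kappa=(a,b)$;
- the variety $\operatorname{Isom}(D,D')$, for the sum of the classes of two quaternion algebras $D$ and $D'$.

In both cases $K(W)\sim K(\kappa)$, since each variety becomes rational over the function field of the other.

**Lemma 5.** *Let $W$ be one of these splitting varieties for $\kappa$. Let $r\in K$ be a nonsquare and $c$ an indeterminate. Then*
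$$K(c)\big(\kappa+(c,r)\big)\sim K\big(R_{K(\sqrt r)/K}W\big),$$
*where $R$ denotes Weil restriction.*

*Proof.* Call the two fields $M$ and $M'$. The field $M(\sqrt r)$ splits $\kappa$, so the Weil restriction is rational over $M$.

The field $M'(\sqrt r)$ also splits $\kappa$, so $\kappa=(c',r)$ over $M'$ for some $c'$. Thus $\kappa+(c,r)=(cc',r)$ over $M'(c)$. Its splitting variety $cc'=x^2-ry^2$ has function field $M'(x,y)$.

The free compositum of $M$ and $M'$ over $K$ is therefore purely transcendental over each of them. ∎

### 5.2. The obstruction classes

By Proposition 1 we may discard the variables $h$ and compute (1) from $Q_g$. In particular, the degrees $2m$ and $2m+1$ give the same answer. Write $\alpha_n^\pm$ for the resulting class for $\tilde S_n^\pm$.

For $m=2$, put $r=-\beta_1$ and rescale $c$. Proposition 3 gives $Q_g=\langle1,1-r,c,-cr\rangle$. Its discriminant is $r(r-1)$ and its Witt invariant is $(c,r)+(1-r,-1)$. After rescaling $c$ by $-2$,
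$$\alpha_4^-=\mathbb H+(2,1-r)+(c,r). \tag{6}$$

For $m=3$ or $5$, we have $Q_g=Q'\perp\langle2,2c_0\rangle$, where $Q'$ is the form for $m-1$. With $\delta=d(Q')$,
$$d(Q_g)=\delta c_0,\qquad w(Q_g)=w(Q')+(2\delta,c_0).$$
For the alternating group we set $c_0=\delta z^2$, with $z$ a new free variable. The obstruction becomes $w(Q')+(-2,\delta)$. Consequently:

- $\tilde S_4^-,\tilde S_5^-,\tilde A_6,\tilde A_7$ all reduce to the class $\alpha_4^-$;
- $\tilde S_8^-,\tilde S_9^-,\tilde A_{10},\tilde A_{11}$ all reduce to the class $\alpha_8^-$.

For the symmetric group the same formulas give $\alpha_6^-=\alpha_4^-+(c_0,-\delta)$ and $\alpha_6^+=\alpha_4^-+(-c_0,\delta)$. After a monomial change of $c$ and $c_0$, these become
$$\alpha_6^\pm=\mathbb H+(c_0,\pm(r-1))+(c,r). \tag{7}$$

For $m=4$ we use
$$d(T(\tau))=\tau_1\tau_3,\qquad w(T(\tau))=(-\tau_2,-\tau_3)+(-1,-\tau_1\tau_3).$$
Put $e=\gamma_1\gamma_3$ and $r=\beta_1\beta_3$. Then $d(Q_g)=er$, and
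$$w(Q_g)=(-\gamma_2,-\gamma_3)+(-\beta_2,-\beta_3)+(ce,r)+(-2,er).$$
Renaming $ce$ as $c$, we obtain
$$\alpha_8^-=(-\gamma_2,-\gamma_3)+(-\beta_2,-\beta_3)+(c,r). \tag{8}$$
If $\sqrt{-1}\in k$, then $\alpha_8^+=\alpha_8^-$.

### 5.3. The class (6)

Suppose $\sqrt2\in k$. Then the class is $\mathbb H+(c,r)$, exactly as in [M06]. Viewed over $k$, the variety $\operatorname{Isom}((c,r),\mathbb H)$ consists of the anticommuting pairs of invertible pure quaternions in $\mathbb H$. It is rational.

Suppose instead that $\sqrt2\notin k$ and that $-1$ is a sum of two squares in $k(\sqrt2)$. Then $\mathbb H=(2,e)$ for some $e\in k^\times$, and the class is $(2,e(1-r))+(c,r)$. Lemma 5, applied to the conic $x^2-2y^2=e(1-r)$, gives the variety
$$x_0x_1=2y_0y_1,\qquad x_0^2-2y_0^2+r(x_1^2-2y_1^2)=e(1-r).$$
Solving for $x_1$ and then for $r$ shows that it is rational.

This proves the positive part of Theorem B(2).

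### 5.4. The classes (7)

By Lemma 5 we must consider the $k$-variety of tuples $(r,c_0,x,y)$, where $x$ and $y$ are pure quaternions in $\mathbb H[\sqrt r]$ and
$$x^2=\pm(r-1),\qquad y^2=c_0,\qquad xy=-yx.$$
Write $x=x_0+\sqrt r\,x_1$. The first equation says that $x_0$ and $x_1$ anticommute and that $x_0^2+rx_1^2=\pm(r-1)$. Anticommuting pairs form a rational variety, and the last equation determines $r$.

The element $j=x_0x_1$ anticommutes with $x$. So $y=(\lambda+\mu x)j$ for scalars $\lambda=\lambda_0+\lambda_1\sqrt r$ and $\mu=\mu_0+\mu_1\sqrt r$, and then $y^2=(\lambda^2-x^2\mu^2)j^2$. The equation $y^2=c_0$ imposes $\lambda_0\lambda_1=x^2\mu_0\mu_1$, which determines $\lambda_1$. It then determines $c_0$.

The variety is therefore rational. This settles $\tilde S_6^\pm$ and $\tilde S_7^\pm$.

### 5.5. The class (8)

Put $K=k(p,r)$, $x=\beta_3$ and $P(x)=x^2-px+r$. Then $k(\beta_1,\beta_2,\beta_3)=K(x)$ and $\beta_2=-P(x)/x$. By (4), the algebra $D=(-\gamma_2,-\gamma_3)$ is defined over $K$. Put
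$$\Theta=(-\beta_3,-\beta_2)\cong(-x,P(x)).$$

**Step 1: removing the term $(c,r)$.** Let $W$ be the total space of $\operatorname{Isom}(\Theta,D)$, viewed as a $K$-variety. Its points are triples $(x,I,J)$, where $I,J\in D$ are pure and anticommute, $I^2=-x$, and $J^2=P(x)/x$.

Put $\sigma=2\sqrt r-p$. The map
$$(x,I,J)\longmapsto\xi=I+J+\sqrt r\,I^{-1}$$
is birational from $W$ to the variety of pure $\xi\in D[\sqrt r]$ with $\xi^2=\sigma$. Its inverse sends $\xi_0+\sqrt r\,\xi_1$ to $I=\xi_1^{-1}$ and $J=\xi_0-I$.

Since $P(x)=(x-\sqrt r)^2+\sigma x$, we have $\Theta\cong(\sigma,P(x))$ over $K(x,\sqrt r)$. Lemma 5 therefore replaces (8) by the $K$-variety $W_1$ of triples $(x,\xi,\zeta)$, where $\xi,\zeta\in D[\sqrt r]$ are pure and anticommute, $\xi^2=\sigma$, and $\zeta^2=P(x)$. We show that the generic fibre of the map $W_1\dashrightarrow W$ given by $\xi$ is rational.

Over $K(W)$, let $\xi$ correspond to $(x_0,I,J)$. The element $IJ$ anticommutes with $\xi$ and has square $P(x_0)$. Hence $\zeta=(y+z\xi)IJ$, where $y$ and $z$ are scalars in the quadratic extension by $\sqrt r$. Write a bar for conjugation in that extension. The fibre is given by
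$$\nu:=y^2-\sigma z^2,\qquad \nu=\bar\nu,\qquad P(x)=\nu P(x_0).$$

The condition $\nu=\bar\nu$ defines the cone over a smooth quadric surface with the rational point $(y,z)=(1,0)$. Over the function field of this rational surface, fix a representative $(y,z)$. What remains is the conic $P(x)=\lambda^2\nu P(x_0)$ in the variables $(x,\lambda)$. Its class is
$$(p^2-4r,\ \nu P(x_0))=(p^2-4r,\ \nu).$$
This class vanishes, because $\sigma\bar\sigma=p^2-4r$ and
$$(\nu+y\bar y)^2-\sigma\bar\sigma(z\bar z)^2=\nu(y+\bar y)^2.$$
Thus $K(W_1)\sim K(W)$.

**Step 2: simplifying the symbols.** Write $B=\beta_3$ and $C=\gamma_3$. By (4), $K(x)=k(B,C,\gamma_2)$ and
$$P(B)=\Phi+\gamma_2(C-2B-2),$$
where
$$\Phi=(C-B+1)^2+4B=(B-C+1)^2+4C.$$
These two expressions show that $(\Phi,-B)=(\Phi,-C)=0$.

Replace the coordinate $\gamma_2$ by $u=\Phi/\gamma_2$, and define $X$ by
$$(1+X)u+C=2(1+B).$$
Then $P(B)=-\Phi X$. Hence $\Theta\cong(-B,-X)$ and $D\cong(-C,-u)$.

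**Step 3: parametrization.** Let $N$ denote the reduced norm. By Step 2, $W$ is $k$-birational to the variety of tuples $(B,X,i,j)$, where $i$ and $j$ are anticommuting pure elements of $(-B,-X)$ with
$$(1+X)N(j)+N(i)=2(1+B).$$

Adjoin two variables $\lambda,\mu$. Write $B=\mu^2B_0$ and $X=X_0/\lambda^2$, and identify the algebra with $(-B_0,-X_0)$. Put $y=j/\lambda$ and $z=i+j$.

A general pair $(y,z)$ of pure quaternions determines $j$, as the orthogonal projection of $z$ onto the line through $y$. It therefore determines $\lambda$ and $i$. So the enlarged variety is birational to the affine quadric
$$X_0N(y)+N(z)-2B_0\mu^2=2$$
over $k(B_0,X_0)$.

Let $I_0,J_0$ be the standard generators of $(-B_0,-X_0)$. This smooth quadric has the rational point at infinity
$$(y:z:\mu)=(I_0J_0/X_0:I_0:1).$$
It is therefore rational. This completes the proof of Theorem B(1). ∎

## 6. The negative part of Theorem B(2)

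Assume that $\sqrt2\notin k$ and that $-1$ is not a sum of two squares in $k(\sqrt2)$. Then $\Omega=\langle1,1,1,1\rangle$ is anisotropic over $k(\sqrt2)$.

The existence of a generic polynomial is equivalent to retract rationality of $k(G)$, which is a stable birational invariant. It is also equivalent to the existence of a *generic extension*: a $G$-torsor over an open subset of an affine space that specializes to every $G$-torsor over every field containing $k$ [Sa; JLY, Ch. 5]. By §5.2, it suffices to show that $\tilde A_6$ has no generic extension.

The first step below follows Serre's argument over $\mathbf Q$ [GMS, §33]. For the theorems on quadratic forms, see [Lam].

**Step 1: a generic extension forces a constant trace form.** Suppose a generic extension exists. Let $q$ be the trace form of its sextic algebra over $k(t_1,\dots,t_s)$. Since $d(q)=1$ and $w(q)=0$, Merkurjev's theorem shows that $q-6\langle1\rangle$ lies in $I^3$, the cube of the fundamental ideal. So at every discrete valuation trivial on $k$, the second residue of $q$ lies in $I^2$.

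This residue is represented by a form of rank at most 3. Indeed, a totally ramified extension of degree $e$ is generated by an $e$-th root of a uniformizer $\varpi$. Its trace form is Witt equivalent to $\langle e\rangle$ for odd $e$, and to $\langle e,e\varpi\rangle$ for even $e$. Thus a factor of the completed algebra with residue degree $f$ contributes rank $f$ if $e$ is even, and nothing otherwise.

A form of rank at most 3 in $I^2$ is hyperbolic, so all these residues vanish. By Milnor's exact sequence, applied one variable at a time, the Witt class of $q$ comes from $k$. Specializing to the trivial torsor shows that this class is $6\langle1\rangle$.

By (1) and specialization, every sextic étale algebra with $d=1$ and $w=0$, over any field containing $k$, then has trace form $6\langle1\rangle$. We now construct one that does not.

**Step 2: a quadratic form.** Let $K_0=k(u_1,u_2,u_3)$ and $\lambda=1+2(u_1^2+u_2^2+u_3^2)$. If $\Omega$ represented $\lambda$ over $K_0$, the Cassels–Pfister subform theorem would give $\Omega\cong\langle1,2,2,2\rangle$ over $k$. This is impossible because $\sqrt2\notin k$. So the Pfister form
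$$\Pi=\Omega\perp\langle-\lambda\rangle\Omega$$
is anisotropic over $K_0$. It is hyperbolic over $K_0(\sqrt2)$, where $\lambda$ is a sum of four squares.

Let $K$ be the function field over $K_0$ of the quadric defined by $\psi=\langle\lambda\rangle\Omega\perp\langle1,-2\rangle$. If $\Pi_K$ were hyperbolic, the subform theorem would make $\psi$ similar to a subform of $\Pi$. Then $\psi$ would have Witt index at least 2 over $K_0(\sqrt2)$, and $\Omega$ would be isotropic over that field. This is impossible, since $K_0(\sqrt2)$ is purely transcendental over $k(\sqrt2)$.

Hence, over $K$, the form
$$q_0=\langle1,1\rangle\perp\langle\lambda\rangle\Omega$$
is not isomorphic to $6\langle1\rangle$, although $d(q_0)=1$ and $w(q_0)=0$.

**Step 3: $q_0$ is a trace form.** Since $\psi_K$ is isotropic, $q_0\cong\langle1,2\rangle\perp q'$ with $d(q')=2$. Over $K(\sqrt2)$ we have $q'\cong\Omega$, so $q'$ represents 1 there. This means that there are orthogonal vectors $x_0,x_1$ over $K$ with
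$$q'(x_0)+2q'(x_1)=1.$$
These pairs form the Weil restriction of a rational quadric, and $q'(x_0)$ is nonconstant on it. So we may assume that $a=q'(x_0)$ is neither 0 nor 1. Comparing determinants gives, for some $c\in K^\times$,
$$q_0\cong\langle1,a,c,ca(1-a)\rangle\perp\langle2,2(1-a)\rangle.$$
This is the trace form of
$$K[y]/\big(y^4-2cy^2+c^2(1-a)\big)\ \times\ K[y]/\big(y^2-(1-a)\big),$$
contradicting Step 1. Theorem B is proved. ∎
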